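\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\title{The Limiting Tree Determines the SIRS Epidemic Threshold\\ on Sparse Random Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lalley and Su (2017) and Mourrat and Valesin (2016) proved that the SIS epidemic has the same threshold on a random regular graph as on the infinite regular tree. Their arguments need monotonicity, which is lost when recovered vertices are temporarily immune. For the resulting SIRS process on sparse random graphs, long survival was known for power-law degrees (He, Dhara and Mukherjee, 2026) and when infection and loss of immunity are both fast (Lam and Nguyen, 2026).

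We show that the SIRS threshold is also that of the limiting tree. Let $\theta$ be the survival probability on this tree. For all infection and waning rates, an epidemic started from one random vertex lasts for time $e^{\Theta(n)}$ with probability tending to $\theta$, and otherwise dies out in bounded time. Moreover, the critical process on the tree dies out. We prove this for random $d$-regular graphs with $d\ge5$, for configuration models whose degrees are bounded and not too spread out, and for power laws with exponent $\tau>3$. For every degree distribution with minimum degree at least three and a finite moment of order greater than two, the same dichotomy holds whenever the tree process survives weakly, and whenever the SIR reproduction number is at least one.

In place of monotonicity, we prove that weak survival on a tree forces exponential growth there, however the rest of the network interferes.
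\end{abstract}

\section{Introduction}

An infection that can return to the same individual may vanish from a large network soon after it is introduced. It may also become endemic and persist for a time exponential in the size of the network. The epidemic threshold separates these two behaviors. A sparse random graph looks like a tree near a typical vertex, so one expects its threshold to be that of an infinite tree.

\paragraph{SIS and the local limit.}
For the SIS process, or contact process, this expectation is a theorem on random regular graphs. Lalley and Su \cite{LS} and Mourrat and Valesin \cite{MV} showed that the extinction time is exponential above the survival threshold of the regular tree, and \cite{MV} showed that it is logarithmic below. On the tree, the critical process dies out \cite{Pem,MSZ}. For configuration models, the threshold is zero for power-law degrees \cite{CD}, and it is positive exactly when the degrees have an exponential moment \cite{BNNS}. See \cite{JLM} for the comparison with the local limit in that setting. These results use the fact that extra infections never harm the contact process, so any inconvenient part of the graph can be ignored.

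\paragraph{SIRS model and recent literature.}
In the SIRS process a recovered vertex is immune until its immunity wanes, at rate $\rho$. An extra infection can now do harm, since it leaves an immune vertex behind. Friedrich et al.\ \cite{FGKKP} proved that survival is only polynomial on stars, with the exact order found in \cite{LNY}, and that it can be exponential on dense expanders.

He, Dhara and Mukherjee \cite{HDM} showed that the threshold is zero on configuration models with power-law exponent $\tau>2$, contrary to a conjecture from physics. They obtained survival for time $\exp(n^{1-\delta})$. Related bounds appear in \cite{CSW,GKK}. Lam and Nguyen \cite{LN} proved survival for time $e^{\Theta(n)}$ for all rates when $\tau\in(2,3)$, and for general degrees when both the infection rate and $\rho$ are large.

\paragraph{The threshold problem.}
These works leave open where the threshold lies when it is not zero. The physics literature offers several competing mean-field approximations \cite{FSP,Silva}. The rigorous lower bounds for sparse graphs keep only those transmissions that succeed regardless of the state of the target. This gives a monotone process, an idea that goes back to \cite{AS} and is also used on $\mathbb Z$ in \cite{MSTV}. It discards a fixed fraction of the infections, so it cannot be expected to reach the true threshold. To our knowledge, no positive SIRS threshold has been identified on a sparse random graph.

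\paragraph{Our contribution.}
We identify the threshold, and also the probability of an endemic outbreak. For random $d$-regular graphs with $d\ge5$ and two other families of configuration models, a single infection lasts for time $e^{\Theta(n)}$ with probability tending to the survival probability on the limiting tree. This holds at every pair of rates, including critical ones. For general degree distributions we prove the same statement under either of two conditions: weak survival on the tree, or $R_0\ge1$. In particular, any positive rate of waning makes the infection endemic as soon as the SIR epidemic is critical or supercritical.

The difficulty is that a growing outbreak might be extinguished by infections arriving from elsewhere. We treat the rest of the network as an opponent who controls one edge, and show that this opponent cannot stop exponential growth. If it sends many infections, those infections produce the growth. If it sends few, then with positive probability the tree process runs undisturbed.

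\section{Model and Preliminaries}

\subsection{SIRS Process}
Each vertex of a simple graph is susceptible, infected or recovered. A susceptible vertex becomes infected at rate $\lambda$ times its number of infected neighbors. An infected vertex recovers at rate $1$, and a recovered vertex becomes susceptible at rate $\rho$. We write $I_t$ for the infected set and $T=\inf\{t:I_t=\emptyset\}$ for the extinction time. The process \emph{survives} if $T=\infty$.

\subsection{Harris Construction}
We build the process from independent Poisson processes. Each vertex carries \emph{recovery marks} at rate $1$ and \emph{waning marks} at rate $\rho$. Each oriented edge carries \emph{arrows} at rate $\lambda$. An arrow infects its head if its tail is infected and its head is susceptible. We use two elementary facts.

A \emph{forced step} from $u$ to a neighbor $v$ during $(s,s+1]$ is the following event: neither vertex has a recovery mark in $(s,s+1]$, $v$ has a waning mark in $(s,s+\frac12]$, and there is an arrow from $u$ to $v$ in $(s+\frac12,s+1]$. Its probability is
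\[
\kappa:=e^{-2}(1-e^{-\lambda/2})(1-e^{-\rho/2}).
\]
On this event, if $u$ is infected at time $s$ then $v$ is infected at time $s+1$, whatever happens elsewhere. This device is taken from \cite{HDM}.

A self-avoiding path is \emph{traversable} during a time interval if its successive edges carry arrows at increasing times in that interval. For a path with $k$ edges and an interval of length $t$,
\begin{equation}\label{eq:speed}
\P(\text{the path is traversable})\le(\lambda t)^k/k!.
\end{equation}
On a tree, the infection can get from $u$ to $v$ only if the path from $u$ to $v$ is traversable.

\subsection{The Configuration Model and Its Local Limit}
Throughout, $D$ is an integer-valued random variable with
\begin{equation}\label{eq:standing}
D\ge3\qquad\text{and}\qquad \E D^b<\infty\ \text{ for some }b>2.
\end{equation}
Take i.i.d.\ copies $d_1,\dots,d_n$ of $D$, increasing $d_n$ by one if their sum is odd. Give vertex $v$ exactly $d_v$ half-edges, and pair the half-edges uniformly. Let $G_n$ be the simple graph obtained by erasing loops and repeated edges.

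Define $\xi\ge2$ by $\P(\xi=k)=(k+1)\P(D=k+1)/\E D$, and put $m=\E\xi<\infty$. Let $\T$ be the Galton--Watson tree with offspring law $\xi$ and generation sizes $Z_k$. The subtree of descendants of a vertex $z$, including $z$, is $\T_z$. Let $\TT$ be the tree whose root has $D$ children, each carrying an independent copy of $\T$. Then $G_n$ converges locally in probability to $\TT$ \cite[Theorem 4.1]{vdH}: for each $r$, the empirical law of the $r$-neighborhoods in $G_n$ converges in probability to the law of the $r$-neighborhood of the root of $\TT$.

Start the process on $\TT$ with the root infected and all other vertices susceptible. By \eqref{eq:speed}, only finitely many vertices are infected in finite time. On survival, infinitely many vertices are eventually infected, almost surely. Indeed, in each unit of time a given finite set has a fixed chance that all its vertices have recovery marks and send no arrows. Averaging over the tree, define
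\[
\theta=\theta(\lambda,\rho):=\P(T=\infty),\qquad
\theta_w:=\P(T=\infty,\ \text{the root is infected finitely often}).
\]
The process \emph{survives weakly} if $\theta_w>0$. The SIR reproduction number is $R_0:=m\lambda/(1+\lambda)$.

\subsection{Main Results}
Our first two theorems hold for all rates, provided that one of the following conditions is satisfied:
\begin{enumerate}[(A)]
\item $D=d$ is constant, with $d\ge5$;
\item $D\le1+(m-1)^2/4$ almost surely;
\item $\P(D\ge k)\ge k^{-a}$ for some $a>0$ and all large $k$.
\end{enumerate}
For example, (B) holds for every law supported on $[d,1+(d-2)^2/4]$. Condition (C), together with \eqref{eq:standing}, covers the power laws with $\tau>3$.

\begin{theorem}\label{thm:sharp}
Assume {\rm(A)}, {\rm(B)} or {\rm(C)}, and fix any $\lambda,\rho>0$. There are $c,C>0$ such that the SIRS process on $G_n$ has the following properties.
\begin{enumerate}[\rm(i)]
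\item If initially one uniformly chosen vertex is infected and all others are susceptible, then
\[
\lim_{n\to\infty}\P(e^{cn}\le T\le e^{Cn})=\theta,\qquad
\lim_{u\to\infty}\lim_{n\to\infty}\P(T\le u)=1-\theta.
\]
\item Suppose that $\theta>0$. For every $\varepsilon>0$ and all initial states with at least $\varepsilon n$ infected vertices, which may depend on the graph, $\P(e^{cn}\le T\le e^{Cn})\to1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:critical}
Assume {\rm(A)}, {\rm(B)} or {\rm(C)}. The set $\{(\lambda,\rho):\theta>0\}$ is open and contains $\{R_0\ge1\}$. At each of its boundary points in $(0,\infty)^2$, the function $\theta$ is zero and continuous. Under {\rm(C)}, this set is all of $(0,\infty)^2$.
\end{theorem}

Thus $\lambda_c(\rho):=\inf\{\lambda:\theta(\lambda,\rho)>0\}$ is also the threshold for a single infection to become endemic on $G_n$. Under (A) or (B), let $\Delta$ be the maximal value of $D$. Comparison with a branching process gives $\lambda_c\ge1/\Delta$. By Theorem~\ref{thm:critical}, the process dies out at $\lambda_c$, and $\lambda_c$ is strictly below the SIR threshold $1/(m-1)$ for every $\rho>0$.

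Both theorems will follow from a result for general degree distributions.

\begin{theorem}\label{thm:general}
Let $D$ satisfy \eqref{eq:standing}, and fix $\lambda,\rho>0$. Suppose that
\[
{\rm(a)}\ \ \theta_w>0,\qquad\text{or}\qquad{\rm(b)}\ \ R_0\ge1,\qquad\text{or}\qquad{\rm(c)}\ \ \text{condition {\rm(C)} holds}.
\]
Then $\theta>0$ in a neighborhood of $(\lambda,\rho)$, and conclusions {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm:sharp} hold.
\end{theorem}

\begin{remark}
For power laws with $\tau>3$, Theorem~\ref{thm:sharp} raises the time $\exp(n^{1-\delta})$ of \cite{HDM} to the optimal order. It also gives the exact limiting probability of long survival from one vertex in a susceptible population, where \cite{HDM} gave a positive lower bound.
\end{remark}

\begin{remark}
The proof uses $G_n$ only through local convergence, a linear bound on the number of edges, and Lemma~\ref{lem:sparse}. These properties persist if we condition the pairing to be simple, an event whose probability is bounded below \cite{Jan}. The theorems therefore hold for uniformly random simple graphs, and in particular for the uniformly random $d$-regular graph.
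\end{remark}

\begin{remark}
Three things are not proved here. First, for general $D$, including $d=3,4$, we do not treat parameters with $R_0<1$ and $\theta>\theta_w=0$. Lemma~\ref{lem:weak} shows that there are none under (A) or (B). Second, we do not prove that $\theta$ is monotone in $\lambda$. Our theorems compare the graph with the tree at each pair of rates, so they do not need this. Third, when $\theta=0$ we prove fast extinction from a single infection, but not from the fully infected state.
\end{remark}

\subsection{Proof Outline}

\paragraph{STEP 1: Growth against interference.}
A subtree communicates with the rest of the graph through one edge. In Section~\ref{sec:robust} we let an opponent control this edge, and show that the infection in the subtree still grows exponentially. The key is Lemma~\ref{lem:dichotomy}. Either the parent of a vertex $y$ is infected for so long that $y$ is very likely to be infected, or there is a fixed chance that exactly one infection crosses to $y$. In the second case, weak survival below $y$ produces as many new starting points as we wish.

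\paragraph{STEP 2: Doubling the infected set.}
Suppose that many infected vertices are attached to disjoint subtrees that are free of infection. Proposition~\ref{prop:double} shows that the infection then multiplies, with exponentially small failure probability. The subtrees are dependent, but Lemma~\ref{lem:product} shows that a common opponent gains nothing by playing against all of them at once.

\paragraph{STEP 3: A core in the random graph.}
In Section~\ref{sec:core} we remove a very small set of vertices from $G_n$. In the remaining core, every small set has many subtrees of the kind needed in STEP~2.

\paragraph{STEP 4: From one infected vertex to exponential time.}
On survival, the tree process grows quickly enough to become large while it is still inside the core. Repeated doubling then takes it to linear size and keeps it there. This is done in Section~\ref{sec:main}.

\section{Robust Growth on Galton--Watson Trees}\label{sec:robust}

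\begin{definition}[Protocol]
A \emph{protocol} on a rooted tree has a locally finite set of times, each of which is a \emph{probe} or a \emph{push}. At a probe, the protocol learns whether the root is infected. At a push, it decides from the answers received so far whether to send an infection to the root. This infection takes effect if the root is susceptible. Between these times the tree follows the SIRS dynamics.
\end{definition}

We must also allow for immunity left over from earlier waves.

\begin{definition}[Value]
Suppose that some vertices of $\T$ are declared \emph{defects}. An initial state is \emph{admissible} if the root is the only infected vertex and every recovered vertex is a defect. If the root is not a defect, put
\[
V_t(\T):=\inf\ \E\int_0^t|I_s|\,ds,
\]
where the expectation is over the marks and the infimum is over all protocols and admissible states. Define $V_t^r(\T)$ in the same way, with the integral stopped when a vertex of generation $r$ is first infected. If the root is a defect, put $V_t=V_t^r=0$.
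\end{definition}

The value $V_t$ is nondecreasing in $t$, and $V_1\ge1-e^{-1}>\frac12$ if the root is not a defect. Every infected vertex is joined to the root by a traversable path, so \eqref{eq:speed} gives
\begin{equation}\label{eq:trunc}
0\le V_t-V_t^r\le t(Z_0+\dots+Z_r)\sum_{k\ge r}Z_k\frac{(\lambda t)^k}{k!}.
\end{equation}
Since $V_t^r$ depends only on generations $0,\dots,r$, this also shows that $V_t$ is measurable.

\begin{definition}[Robust growth]
The rates $(\lambda,\rho)$ have \emph{robust growth} if there are $\alpha,p,q\in(0,1)$ such that, when each vertex of $\T$ is independently a defect with probability $q$,
\[
\P\big(V_t(\T)\ge e^{\alpha t}\big)\ge p\qquad\text{for all large }t.
\]
\end{definition}

The goal of this section is the following result.

\begin{proposition}\label{prop:robust}
Under any of the hypotheses {\rm(a)}, {\rm(b)}, {\rm(c)} of Theorem~\ref{thm:general}, robust growth holds throughout a neighborhood of $(\lambda,\rho)$.
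\end{proposition}

\subsection{Restarting in a Subtree}

\begin{lemma}\label{lem:restart}
Run any protocol on $\T$ from an admissible state. Let $z$ be a vertex other than the root, and $\sigma_z$ its first infection time. On $\{\sigma_z<\infty\}$, the conditional expectation of $\int_{\sigma_z}^{\sigma_z+t}|I_s\cap\T_z|\,ds$, given the marks up to time $\sigma_z$, is at least $V_t(\T_z)$.
\end{lemma}

\begin{proof}
We may assume that $z$ is not a defect. No vertex of $\T_z$ is infected before $\sigma_z$, so the state of $\T_z$ at that time is admissible. Condition also on all future marks outside $\T_z$, including the arrows between $z$ and its parent. The future marks inside $\T_z$ keep their law.

Regard each arrow from $z$ to its parent as a probe, and each arrow from the parent to $z$ as a push. The state of the parent at any time is a function of the conditioned marks and the answers to earlier probes. Hence the process on $\T_z$ is driven by a protocol.
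\end{proof}

\subsection{Growth from Weak Survival}

The \emph{free process} on $\T$ has no protocol and ignores the defects. It starts with the root infected and all other vertices susceptible. Give the root an extra Poisson process of \emph{leak marks}, of rate $\lambda$. A \emph{leak} occurs when such a mark finds the root infected. Let $w(\T)$ be the probability, given $\T$, that the free process survives without any leak.

An edge is \emph{fresh} if its upper endpoint is infected and its lower endpoint has never been infected. Let $\tau_M$ be the first time at which there are at least $M$ fresh edges.

\begin{lemma}\label{lem:free}
For every $M$, almost surely $\tau_M<\infty$ on survival. If $\theta_w>0$, then $w(\T)>0$ almost surely.
\end{lemma}

\begin{proof}
When a vertex $u_0$ is first infected, let $u_1,\dots,u_{M-1}$ be its successive first children. With a probability that depends only on $M$ and $\lambda$, three things happen in the next unit of time: no $u_i$ has a recovery mark, the infection moves down this path, and no $u_i$ sends an arrow to its second child. There are then $M$ fresh edges. On survival there are infinitely many such trials, so L\'evy's zero--one law gives the first claim.

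On the event defining $\theta_w$, there are an integer time and a child $y$ of the root such that, from that time on, the root stays susceptible and $\T_y$ always contains infection. From then on $\T_y$ receives no infection, and no arrow from $y$ to the root finds $y$ infected. Hence, for a set of trees $\T$ of positive probability, there is a state with finitely many non-susceptible vertices from which survival without leaks has positive probability.

The free process reaches any such state without a leak with positive probability. It can infect a large finite subtree, and then the appropriate vertices can recover and lose their immunity. Thus $\P(w(\T)>0)>0$.

Since $Z_k\ge2^k$, almost surely some vertex $z$ has $w(\T_z)>0$. The free process can reach, without a leak, the state in which $z$ is infected and all other vertices are susceptible. Using the arrows from $z$ to its parent as leak marks for $\T_z$, we conclude that $w(\T)>0$.
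\end{proof}

Fix integers $M,h,u$. Let $\mathcal E$ be the event that $\tau_M\le u$, and that up to time $\tau_M$ there is no leak and no infection in generation $h$. On $\mathcal E$, let $z_1,\dots,z_M$ be the lower endpoints of $M$ fresh edges at time $\tau_M$, chosen by a fixed rule. Their subtrees are disjoint. With the tree and the defects fixed, put
\[
F_t(\T):=\E\Big[\one_{\mathcal E}\sum_{i=1}^MV_t(\T_{z_i})\Big]
\]
if generations $0,\dots,h$ contain no defect, and $F_t(\T):=0$ otherwise. Finally, let
\[
c_2:=\frac{\lambda}{1+\lambda}(1-e^{-1-\lambda}),\qquad c_1:=\frac{\lambda c_2}{64}.
\]
The essential feature of the next lemma is that $c_1$ does not depend on $M$, $h$ or $u$.

\begin{lemma}\label{lem:dichotomy}
If the root $x$ of $\T$ is not a defect, then
\[
V_{t+u+2}(\T)\ge\sum_{y\text{ child of }x}\min\big\{\tfrac34V_t(\T_y),\ c_1F_t(\T_y)\big\}.
\]
\end{lemma}

\begin{proof}
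Fix a protocol, an admissible state, and a child $y$ with $F_t(\T_y)>0$. It suffices to bound $\E\int_0^{t+u+2}|I_s\cap\T_y|\,ds$ from below by the corresponding minimum.

Delete $\T_y$ and run the same protocol with the same marks. Call this the \emph{cut process}. Let $\mathcal J$ be the set of times in $[0,u+1]$ at which $x$ is infected in the cut process, and let $|\mathcal J|$ be its Lebesgue measure. The arrows from $x$ to $y$ are independent of $\mathcal J$, and $y$ is first infected at the first such arrow in $\mathcal J$. Hence
\[
\P(\sigma_y>u+1)=\E e^{-\lambda|\mathcal J|}.
\]
If this is at most $\frac14$, then Lemma~\ref{lem:restart} gives the lower bound $\frac34V_t(\T_y)$.

Suppose instead that $\E e^{-\lambda|\mathcal J|}>\frac14$. Put $\mathcal J_0=\mathcal J\cap[0,1]$. Since $x$ is infected until its first recovery mark, $\P(|\mathcal J_0|<\frac18)\le\frac18$. Let $\mathcal L$ be the event that $\mathcal J$ contains exactly one arrow from $x$ to $y$, and that this arrow lies in $\mathcal J_0$. Then
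\[
\P(\mathcal L)=\E\big[\lambda|\mathcal J_0|e^{-\lambda|\mathcal J|}\big]\ge\frac\lambda8\Big(\frac14-\frac18\Big)=\frac\lambda{64}.
\]

When $\sigma_y\le1$, start a free process on $\T_y$ at time $\sigma_y$. It uses the marks in $\T_y$, with the arrows from $y$ to $x$ as its leak marks. Given $\sigma_y$, this free process is independent of $\mathcal L$. Put $\tau'=\sigma_y+\tau_M$. Let $\mathcal L'$ be the event that $\sigma_y\le1$, the free process satisfies $\mathcal E$, and $\mathcal J$ contains no arrow from $x$ to $y$ in $(\sigma_y,\tau']$. Then $\mathcal L\cap\mathcal E\subseteq\mathcal L'$, and $\mathcal L'$ is determined by the marks up to time $\tau'$.

On $\mathcal L'$, no infection crosses the edge $xy$ during $(\sigma_y,\tau']$, and the infection in $\T_y$ meets no defect. So, up to time $\tau'$, the true process agrees with the cut process outside $\T_y$ and has the same infected set as the free process inside $\T_y$. At time $\tau'\le u+1$, each $z_i$ is susceptible and has an infected parent. It is therefore infected by time $\tau'+1$ with conditional probability at least $c_2$. By Lemma~\ref{lem:restart}, the quantity we are bounding is at least
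\[
c_2\,\E\Big[\one_{\mathcal L'}\sum_iV_t(\T_{z_i})\Big]\ge c_2\,\P(\mathcal L)F_t(\T_y)\ge c_1F_t(\T_y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:robust} under {\rm(a)}]
Let $\varepsilon=2^{-11}$. Using Lemma~\ref{lem:free}, choose constants in the following order:
\begin{enumerate}[1.]
\item $w_0>0$ with $\P(w(\T)>2w_0)>1-\varepsilon$;
\item $M$ with $c_1w_0M>48$ and $e^{-M/8}\le\varepsilon w_0$;
\item $u$ and $h$ with $\P\big(\P(\mathcal E\mid\T)>2w_0\big)>1-\varepsilon$;
\item $q>0$ so small that, with probability at least $1-\varepsilon$, generations $0,\dots,h$ contain no defect.
\end{enumerate}
The probability $\P(\mathcal E\mid\T)$ depends only on generations $0,\dots,h$ and is continuous in $(\lambda,\rho)$. Hence the inequalities in items 2--4, which are all that we use below, remain true in a neighborhood of $(\lambda,\rho)$.

We claim that, for all $t,g>0$,
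\begin{equation}\label{eq:induct}
\P(V_t\ge g)\ge\tfrac12\quad\Longrightarrow\quad\P(V_{t+6(u+2)}\ge2g)\ge\tfrac12.
\end{equation}
Since $\P(V_1\ge\frac12)\ge\frac12$, this implies robust growth.

Assume the left side of \eqref{eq:induct}. Up to time $\tau_M$, the free process reveals nothing about the subtrees $\T_{z_i}$ or their defects. Given its history, they are therefore independent copies of $\T$ with defects. By Hoeffding's inequality, the probability that $\mathcal E$ occurs and fewer than $M/4$ of them have $V_t\ge g$ is at most $e^{-M/8}\le\varepsilon w_0$. By Markov's inequality, the conditional probability of this event, given the tree and the defects, exceeds $w_0$ with probability at most $\varepsilon$. Together with items 3 and 4, this shows that with probability at least $1-3\varepsilon$,
\begin{equation}\label{eq:F}
c_1F_t(\T)\ge c_1w_0Mg/4\ge12g.
\end{equation}

Consider the binary subtree of height $6$ formed by first and second children. It has $127$ vertices and $64$ leaves. With probability at least $1-381\varepsilon-e^{-8}>\frac12$, the subtree of each of its vertices satisfies \eqref{eq:F}, and at least $16$ of its leaves have $V_t\ge g$. On this event none of its vertices is a defect. Since $F_t$ is nondecreasing in $t$, Lemma~\ref{lem:dichotomy} gives by induction, for each vertex $x$ lying $j$ levels above the leaves,
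\[
V_{t+j(u+2)}(\T_x)\ge\big(\tfrac34\big)^j\min\Big\{\sum_{\text{leaves }z\in\T_x}V_t(\T_z),\ 16g\Big\}.
\]
At the root, the right side is $16(\frac34)^6g>2g$. This proves \eqref{eq:induct}.
\end{proof}

\subsection{Growth from the Reproduction Number or from Hubs}

\begin{lemma}\label{lem:linear}
Let $r\ge1$, $u>0$ and $\beta\in(0,1]$, and let $\mathcal A$ be an event determined by generations $0,\dots,r$ of $\T$. Suppose that on $\mathcal A$, under every protocol and from every admissible state, each non-defect vertex of generation $r$ is infected by time $u$ with probability at least $\beta$. If $\beta\,\E[Z_r\one_{\mathcal A}]>1$, then robust growth holds.
\end{lemma}

\begin{proof}
On $\mathcal A$, if the root is not a defect, Lemma~\ref{lem:restart} gives $V_{t+u}(\T)\ge\beta\sum_zV_t(\T_z)$, where the sum is over generation $r$.

Choose $K$ large and $q$ small so that $\mu:=(1-q)\E[(Z_r\wedge K)\one_{\mathcal A}]>1/\beta$. Define a branching process $(Y_k)$ as follows. If $\T_x\in\mathcal A$, the offspring of $x$ are the non-defects among the first $K$ vertices in generation $r$ of $\T_x$. Otherwise $x$ has no offspring. If the root is not a defect, then $V_{1+ku}\ge\beta^kY_k/2$. The offspring law is bounded and has mean $\mu>1$, so the Paley--Zygmund inequality shows that $\P(Y_k\ge\mu^k/2)$ is bounded below.
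\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:robust} under {\rm(b)}]
Let $x$ be the root, $y$ a non-defect child, and $y'$ another child. Let $u\ge4$. Each of the following two events implies that $y$ is infected by time $u$.

The first event is that an arrow from $x$ to $y$ occurs before time $u$ and before the first recovery mark of $x$. Its probability is $\frac\lambda{1+\lambda}(1-e^{-(1+\lambda)u})$.

The second event is that there is no arrow from $x$ to $y$ in $(0,2]$, that $x$ has a recovery mark in $(1,2]$ while $y'$ has none, and that there are forced steps from $x$ to $y'$ during $(0,1]$, from $y'$ to $x$ during $(2,3]$, and from $x$ to $y$ during $(3,4]$. Its probability is $e^{-2\lambda-1}(1-e^{-1})\kappa^3$.

The two events are disjoint. Let $\beta$ be the sum of their probabilities. If $R_0\ge1$ and $u$ is large, then $m\beta>1$, and this inequality persists for nearby rates. Apply Lemma~\ref{lem:linear} with $r=1$.
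\end{proof}

The remaining case uses the hierarchical star of \cite{HDM}. We include a short proof that it lives long under every protocol.

\begin{proof}[Proof of Proposition~\ref{prop:robust} under {\rm(c)}]
Let $\lambda,\rho>0$ be arbitrary. After increasing $a$, we may assume that $a$ is an integer and $\P(\xi\ge k)\ge k^{-a}$ for large $k$. Fix $M$, and let $k\to\infty$. Let $\mathcal A$ be the event that the root $x$ has children $x_1,\dots,x_M$ with at least $k$ children each. By requiring $x$ to have at least $k^{a+1}$ children, we see that $\P(\mathcal A)\ge\frac12k^{-a(a+1)}$.

\emph{One star.} Say that $x_i$ is \emph{on} at an integer $s$ if it is infected throughout $[s+1,s+2]$. Call $s$ \emph{receptive} for $x_i$ if $x_i$ has a waning mark in $(s,s+\frac12]$ and no recovery mark in $(s,s+2]$. For $s'\ge s+2$, a \emph{bridge} from $s$ to $s'$ is a child of $x_i$ that has a waning mark in $(s+1,s+\frac32]$, an arrow from $x_i$ in $(s+\frac32,s+2]$, an arrow to $x_i$ in $(s'+\frac12,s'+1]$, and no recovery mark in $(s+1,s'+1]$. If $x_i$ is on at $s$, there is such a bridge, and $s'$ is receptive, then $x_i$ is on at $s'$.

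Let $\ell=\lfloor\frac14\log k\rfloor$. Call $x_i$ \emph{reliable} on an interval $Q$ of integers if every $\ell$ consecutive elements of $Q$ include a receptive one, and there is a bridge for all $s,s'\in Q$ with $2\le s'-s\le\ell+2$. By induction, a reliable vertex that is on at $s\in Q$ is on at every receptive $s'\in Q$ with $s'\ge s+2$.

There is $\gamma=\gamma(\rho)\in(0,1)$ such that $\ell$ consecutive integers include no receptive one with probability at most $k^{-3\gamma}$. Each child is a bridge for a given pair as above with probability at least a constant times $k^{-1/4}$. So if $|Q|\le2k^\gamma$, then $x_i$ fails to be reliable on $Q$ with probability at most $k^{-\gamma}$, independently over $i$.

\emph{All $M$ stars.} Let $h=\lfloor k^\gamma\rfloor$, $N=\lceil k^{\gamma M/2}\rceil$ and $Q_j=\{jh,\dots,(j+1)h-1\}$. A \emph{relay} from $i$ to $i'$ in $Q_j$ is an integer $s$ with $s-1,s+3\in Q_j$ such that $s$ is receptive for $x_i$, there are forced steps from $x_i$ to $x$ during $(s+2,s+3]$ and from $x$ to $x_{i'}$ during $(s+3,s+4]$, and $x_{i'}$ has no recovery mark in $(s+4,s+5]$. If $x_i$ is on at such an $s$, then $x_{i'}$ is on at $s+3$.

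Let $\mathcal G$ be the event that, for every $j<N$, some $x_i$ is reliable on $Q_j\cup Q_{j+1}$ and $Q_{j+1}$ contains a relay for every pair $(i,i')$. Integers spaced five apart are relays independently, each with a fixed positive probability. Hence, for some $c'>0$,
\[
\P(\mathcal G^c)\le N\big(k^{-\gamma M}+M^2e^{-c'h}\big)\to0.
\]
With probability at least $(\kappa/e)^M$, all the $x_i$ are on at $0$. If $\mathcal G$ also holds, then by induction every $x_i$ is on at some time in each of $Q_0,\dots,Q_N$.

\emph{Reaching generation $r$.} Let $r=\lfloor\gamma M\log k/(4\log\kappa^{-1})\rfloor$, and fix $z$ in generation $r$. For each even $j\le N$, take the first time $s+1$ with $s\in Q_j$ at which $x_1$ is infected, and try forced steps along the path from $x_1$ to $z$. These trials use disjoint time intervals. Each succeeds with conditional probability at least $\kappa^{r+1}\ge\kappa k^{-\gamma M/4}$. The probability that $N/2$ trials take place and all fail therefore tends to $0$. So $z$ is infected by time $(N+2)h$ with probability at least $\beta:=\frac12(\kappa/e)^M$.

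Finally, $\beta\,\E[Z_r\one_{\mathcal A}]\ge\frac12\beta\,2^rk^{-a(a+1)}$. This exceeds $1$ if we choose $M$ large and then $k$ large. Lemma~\ref{lem:linear} applies.
\end{proof}

\section{Doubling the Infected Set}\label{sec:double}

In this section we assume robust growth, with constants $\alpha,p,q$. Put $K=2/p$ and $t_0=\rho^{-1}\log(1/q)$. Choose $a_0\in(0,\frac12]$ with $(\kappa e^{-\lambda})^{a_0}\ge e^{-\alpha/2}$. For large $t$, let
\[
r=\lceil16em^2\lambda t\rceil,\qquad L=\lfloor a_0t\rfloor,\qquad\Lambda=L+2r+1.
\]

\begin{definition}[Good trees and edges]
A rooted tree is \emph{fertile} if $Z_k\le K(2m)^k$ for all $k\le2r$, and independent defects of density $q$ give $V_t^r\ge\frac12e^{\alpha t}$ with probability at least $p/4$. A rooted tree is \emph{$t$-good} if some vertex of generation $L$ has a fertile subtree.

The \emph{branch} of an oriented edge $(v,y)$ is the set of endpoints of the non-backtracking walks of lengths $1,\dots,\Lambda$ that start with $(v,y)$. The edge is \emph{$t$-good} if these endpoints are distinct and different from $v$, and the tree that they form, rooted at $y$, is $t$-good.
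\end{definition}

\begin{proposition}\label{prop:double}
There is $C_0\ge1$ such that the following hold for all large $t$.
\begin{enumerate}[\rm(i)]
\item $\Lambda\le C_0t$ and $\P(\T\text{ is not $t$-good})\le\exp(-e^{t/C_0})$.
\item Consider the process on a finite graph or on $\TT$, from any state with finitely many infected vertices. Let $(v_j,y_j)$, $j\le J$, be $t$-good edges with the $v_j$ distinct and infected. Suppose that their branches are pairwise disjoint and contain no infected vertex. Then, with probability at least $1-2\exp(-e^{-C_0t}J)$, at some time in $[0,2t]$ these branches together contain at least $20J$ infected vertices.
\end{enumerate}
\end{proposition}

To deal with the dependence between the branches, we use the next lemma. It is a form of the parallel repetition property of interactive proofs; see \cite[Appendix C]{Gol}.

\begin{lemma}\label{lem:product}
Let $\omega_1,\dots,\omega_J$ be independent. Finitely many questions are put to $J$ systems in a fixed order, with questions and answers drawn from finite sets. Each answer of system $j$ is a function of $\omega_j$ and the questions it has received so far. Let $f_j\in[0,1]$ be a function of $\omega_j$ and all the questions that system $j$ receives.

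Suppose that $\E f_j\le a_j$ whenever each question to system $j$ is a function of the earlier answers of that system. Then $\E\prod_jf_j\le\prod_ja_j$ whenever each question is a function of the earlier answers of all the systems.
\end{lemma}

\begin{proof}
Given a partial transcript of system $j$, let $\phi_j$ be the largest conditional expectation of $f_j$ that can be reached by continuing to question that system alone. Given the joint transcript, the $\omega_j$ remain independent, and each is conditioned only on its own transcript. A question to system $j$ leaves the other factors of $\prod_i\phi_i$ unchanged and does not increase $\phi_j$ in conditional expectation. So this product is a supermartingale. It starts at a value at most $\prod_ja_j$, and it ends at the conditional expectation of $\prod_jf_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
By Markov's inequality, $Z_k\le K(2m)^k$ for all $k$, except with probability $p/2$. On this event the right side of \eqref{eq:trunc} is at most $2tK^2\sum_{k\ge r}4^{-k}\le1$. So, with probability at least $p/2$ over the tree and the defects, these size bounds hold and $V_t^r\ge\frac12e^{\alpha t}$. It follows that $\T$ is fertile with probability at least $p/4$. Since $Z_L\ge2^L$, it fails to be $t$-good with probability at most $(1-p/4)^{2^L}$. This proves (i).

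\emph{Starting the subtrees.} In branch $j$, choose a vertex $z_j$ of generation $L$ with a fertile subtree, and let $x_j$ be its parent. From now on, count generations from $z_j$. Let $\mathcal S_j$ consist of generations $0,\dots,r$ below $z_j$. Declare a vertex of $\mathcal S_j$ a defect if it has no waning mark in $[0,t_0]$. This happens with probability $q$. Call $j$ \emph{ready} if:
\begin{enumerate}[1.]
\item there are forced steps along the path from $v_j$ to $x_j$ during $(0,L]$, the vertex $x_j$ has no recovery mark in $(L,L+t_0+1]$, and the first arrow from $x_j$ to $z_j$ occurs at a time $\sigma_j\in(L+t_0,L+t_0+1]$;
\item no upward path from generation $2r$ to generation $r$ is traversable during $[0,2t]$;
\item $V_t^r(\mathcal S_j)\ge\frac12e^{\alpha t}$.
\end{enumerate}
These conditions use disjoint sets of marks, also for different $j$. The first has probability at least a constant times $(\kappa e^{-\lambda})^L\ge e^{-\alpha t/2}$. By \eqref{eq:speed}, the second fails with probability at most $K(2m)^{2r}(2\lambda t)^r/r!\le K2^{-r}$. The third has probability at least $p/4$. So each $j$ is independently ready with probability at least $\pi:=c'e^{-\alpha t/2}$, where $c'>0$ is a constant. The number $J'$ of ready indices is at least $\pi J/2$, except with probability $e^{-\pi J/8}$.

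Let $j$ be ready. By condition 2, no infection enters $\mathcal S_j$ from below during $[0,2t]$ before generation $r$ has been infected from above. By condition 3, $z_j$ is not a defect. Hence $z_j$ is infected at time $\sigma_j$, and the state of $\mathcal S_j$ is then admissible. Let $X_j$ be the integral of $|I_s\cap\mathcal S_j|$ from $\sigma_j$ until time $\sigma_j+t\le2t$, or until generation $r$ is first infected if that is earlier. Then $X_j\le\bar X:=2tK(2m)^r$.

\emph{Concentration.} For ready $j$, let $\omega_j$ consist of the marks inside $\mathcal S_j$ after time $\sigma_j$. Condition on all other marks. During $(\sigma_j,2t]$, the set $\mathcal S_j$ interacts with the rest of the graph only at finitely many known times, namely the arrows on its boundary edges. An outgoing arrow asks whether a given vertex is infected. At an incoming arrow, the rest of the graph decides whether to send an infection, and this decision is a function of the earlier answers of all the systems. We are thus in the setting of Lemma~\ref{lem:product}.

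Put $f_j=0$ if an infection is sent to generation $r$ from below before that generation has been infected, and $f_j=e^{-X_j/\bar X}$ otherwise. In the true process the first case does not occur.

Consider any way of questioning system $j$ alone. Answer ``no'' to all its questions about generation $r$, and ignore the infections it sends there. This defines a protocol at the root $z_j$. Unless $f_j=0$, the protocol produces the same process until generation $r$ is infected. So $f_j\le e^{-X/\bar X}$, where $X$ is the stopped integral under the protocol. By condition 3, $\E X\ge g:=\frac12e^{\alpha t}$. By convexity,
\[
\E f_j\le1-(1-e^{-1})g/\bar X\le e^{-g/(2\bar X)}.
\]
Lemma~\ref{lem:product} and Markov's inequality now give
\[
\P\Big(\sum_{j\text{ ready}}X_j\le\frac{J'g}4\Big)\le\exp\Big(-\frac{J'g}{4\bar X}\Big).
\]
If $J'\ge\pi J/2$, then $J'g/4\ge c'e^{\alpha t/2}J/16\ge40tJ$ for large $t$. All the integrals are over subsets of $[0,2t]$, so at some time at least $20J$ vertices of the branches are infected. Both $1/\pi$ and $\bar X$ are $e^{O(t)}$, which gives the stated probability.
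\end{proof}

We first apply doubling on the tree itself. Put $t_k=\lfloor k/(4C_0)\rfloor$.

\begin{proposition}\label{prop:tree}
Under robust growth, $\theta>0$. Moreover, almost surely on survival, the process on $\TT$ satisfies
\begin{equation}\label{eq:fast}
\max_{s\le k^3}|I_s|\ge2^k\qquad\text{for all large }k.
\end{equation}
\end{proposition}

\begin{proof}
For $i\ge2$, let $\sigma$ be the time at which the $i$th distinct vertex, say $x$, is infected. Given the trajectory up to time $\sigma$, the subtree $\T_x$ is a copy of $\T$ in which only $x$ is non-susceptible. We show that \eqref{eq:fast} has conditional probability bounded below, uniformly in $i$ and in the past. Since \eqref{eq:fast} implies survival, this gives $\theta>0$. L\'evy's zero--one law then gives the second claim.

Fix a large $k_0$. Consider the binary subtree of height $k_0$ below $x$ formed by first and second children. With a fixed positive probability, its vertices have no recovery marks in $(\sigma,\sigma+1]$ and its own arrows infect all of them in that interval. Condition on this event.

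By Proposition~\ref{prop:double}(i) and \eqref{eq:speed}, with probability at least $\frac34$ the following hold for every $k\ge k_0$:
\begin{itemize}
\item all vertices in generations $0,\dots,k^4$ of $\T_x$ have $t_k$-good subtrees;
\item no downward path from generation $k_0$ to generation $k^4$ is traversable during $[\sigma,\sigma+k^2]$.
\end{itemize}

Suppose that at a stopping time before $\sigma+k^2$, the infected set $U$ in $\T_x$ has $|U|\ge2^k$. Call a child $y$ of a vertex of $U$ \emph{blocked} if $\T_y$ meets $U$. Sending a blocked $y$ to a highest vertex of $U\cap\T_y$ is injective, so at most $|U|$ children are blocked. Hence at least $|U|/2$ vertices of $U$ have an unblocked child. The subtrees of unblocked children are disjoint.

If the corresponding edges are $t_k$-good, Proposition~\ref{prop:double}(ii) gives $2^{k+1}$ infected vertices in $\T_x$ within time $2t_k$, except with probability $2\exp(-2^{k-1}e^{-k/4})$. For large $k_0$, these probabilities sum over $k\ge k_0$ to less than $\frac14$. Since $1+\sum_{j<k}2t_j\le k^2$, with probability at least $\frac12$ each level $2^k$ is reached by time $\sigma+k^2$. This implies \eqref{eq:fast}.
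\end{proof}

\section{A Core in the Random Graph}\label{sec:core}

Attaching disjoint subtrees to a small infected set is the strategy of \cite{LS,MV}. Here we need the subtrees to be good, and to avoid every infected vertex. Write $e(S)$ for the number of edges spanned by a vertex set $S$.

\begin{lemma}\label{lem:sparse}
There is $C_1>0$ such that, for each $\eta\in(0,1]$, with high probability $e(S)\le(1+\eta)|S|$ for every set $S$ of at most $e^{-C_1/\eta}n$ vertices of $G_n$.
\end{lemma}

\begin{proof}
We work with the multigraph. For a constant $A$, with high probability $\sum_vd_v^b\le An$. Condition on such degrees. A minimal subgraph violating the bound has some number $s$ of vertices, minimum degree at least $2$, and exactly $k=\lfloor(1+\eta)s\rfloor+1\le3s$ edges.

Put $x=(s/n)^{1/b}$ and $z=x^{b-2}\le1$. Call $v$ \emph{heavy} if $d_v>1/x$, and \emph{light} otherwise. The heavy vertices have at most $Anx^{b-1}=As/x$ half-edges. The $2k$ half-edges of the subgraph form a set that meets at most $s$ light vertices, each at least twice. If $N$ is the number of such sets, then
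\[
Nx^{2k}z^s\le(1+x)^{As/x}\prod_{v\text{ light}}\Big(1+z\sum_{i\ge2}\binom{d_v}{i}x^i\Big)
\le\exp\Big(As+zx^2\sum_vd_v^2\Big)\le e^{2As}.
\]
There are at least $3n$ half-edges. So a given set of $2k$ of them is paired within itself with probability at most $(2k/(3n))^k\le(2x^b)^k$. The probability that there is such a subgraph on $s$ vertices is therefore at most
\[
e^{2As}\,8^s\,x^{(b-2)(k-s)}\le\Big(8e^{2A}(s/n)^{\eta(b-2)/b}\Big)^s.
\]
For large $C_1$, this is at most $2^{-s}$ whenever $s\le e^{-C_1/\eta}n$. It tends to $0$ for each fixed $s$, so the sum over $s$ tends to $0$.
\end{proof}

\begin{lemma}\label{lem:core}
Let $\eta=1/(21\Lambda)$ and $\delta\in(0,1)$. Let $G$ be a simple graph on $n$ vertices with $e(S)\le(1+\eta/2)|S|$ whenever $|S|\le\delta n$. Let $B_0$ be the set of vertices with fewer than three outgoing $t$-good edges, and assume that $|B_0|\le\eta\delta n/8$.

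Then there is $B\supseteq B_0$ with $|B|\le4|B_0|/\eta$ and the following property. For every set $U$ disjoint from $B$ with $|U|\le\delta n/(14\Lambda)$, there are at least $|U|/10$ $t$-good edges, leaving distinct vertices of $U$, whose branches are pairwise disjoint and avoid $U\cup B$.
\end{lemma}

\begin{proof}
Let $B$ maximize $e(S)-(1+\eta)|S|$ among the sets $S\supseteq B_0$ with $|S|\le\delta n$. The maximum is at least $-2|B_0|$ and at most $-\eta|B|/2$. Hence $|B|\le4|B_0|/\eta\le\delta n/2$. By maximality, every set $X$ disjoint from $B$ with $|X|\le\delta n/2$ satisfies
\begin{equation}\label{eq:relative}
e(B\cup X)-e(B)\le(1+\eta)|X|.
\end{equation}

Choose three outgoing $t$-good edges at each vertex of $U$. Call such an edge \emph{blocked} if it begins a non-backtracking walk of length at most $2\Lambda$ that ends in $U\cup B$. For each blocked edge choose one such walk, stopped when it first returns to $U\cup B$. Let $H$ be the union of these walks, and let $X$ consist of $U$ and the vertices of $H$ outside $B$. Then $|X|\le7\Lambda|U|\le\delta n/2$.

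Every vertex of $X\setminus U$ has degree at least $2$ in $H$. Suppose that fewer than $|U|/10$ vertices of $U$ have an unblocked edge. The others have degree at least $3$ in $H$, so the degrees in $H$ of the vertices of $X$ sum to at least $2|X|+0.7|U|$. Every edge of $H$ has an endpoint in $X$. Hence
\[
e(B\cup X)-e(B)\ge|X|+0.35|U|\ge\Big(1+\frac1{20\Lambda}\Big)|X|,
\]
which contradicts \eqref{eq:relative}.

So we can choose unblocked edges at $|U|/10$ or more distinct vertices of $U$. Their branches avoid $U\cup B$. Suppose that the branches of $(v,y)$ and $(v',y')$ share a vertex. Take the two walks to that vertex and remove their longest common final segment. Neither walk is used up, since the branches avoid $v$ and $v'$. The first walk, followed by the reverse of the second, then blocks $(v,y)$. This contradiction shows that the branches are disjoint.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

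By local convergence and \eqref{eq:speed}, the process started from a uniformly chosen vertex satisfies, for each fixed $u$,
\begin{equation}\label{eq:local}
\P_{G_n}(T\le u)\to\P_{\TT}(T\le u).
\end{equation}
The right side increases to $1-\theta$ as $u\to\infty$. This proves the second limit in Theorem~\ref{thm:sharp}(i). It also gives $\limsup_n\P(T\ge e^{cn})\le\theta$ for every $c>0$.

With high probability $G_n$ has $O(n)$ edges. In each unit of time there is then probability $e^{-O(n)}$ that every vertex has a recovery mark and there are no arrows. So, from any initial state, $T\le e^{Cn}$ with high probability. Only the lower bounds on $T$ remain.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Propositions~\ref{prop:robust} and~\ref{prop:tree}, robust growth holds and $\theta>0$ in a neighborhood of $(\lambda,\rho)$.

\medskip\noindent\textbf{Step 1: the cores.}
For a large integer $t$, let $\eta=1/(21\Lambda)$ and $\delta=e^{-2C_1/\eta}\ge e^{-42C_0C_1t}$. By local convergence and Proposition~\ref{prop:double}(i), with high probability $|B_0|\le4\exp(-e^{t/C_0})n$. This bound is doubly exponentially small in $t$, whereas $\delta$ is only exponentially small.

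Hence there is $t_*$ such that, for each fixed $t\ge t_*$, Lemmas~\ref{lem:sparse} and~\ref{lem:core} give with high probability a set $B(t)$ with
\[
|B(t)|\le\varepsilon_tn,\qquad\varepsilon_t:=\exp(-\tfrac12e^{t/C_0}).
\]
Let $W(t)$ be its complement, and put $N(t)=\lfloor\delta n/(14\Lambda)\rfloor$. Enlarge $t_*$ so that, for each $t>t_*$ and all large $n$, we have $\varepsilon_{t-1}n\le N(t)/2$. Only finitely many values of $t$ are used at a time, and we fix a graph on which these statements hold for them.

Suppose that exactly $N$ vertices of $W(t)$ are infected, with $1\le N\le N(t)$. Apply Lemma~\ref{lem:core} to this set. The resulting branches lie in $W(t)$ and contain no infected vertex. By Proposition~\ref{prop:double}(ii),
\begin{equation}\label{eq:step}
\P\big(|I_s\cap W(t)|\ge2N\text{ for some }s\le2t\big)\ge1-2\exp(-e^{-C_0t}N/10),
\end{equation}
whatever the states of the other vertices are.

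\medskip\noindent\textbf{Step 2: from the core to exponential time.}
Start with at least $N$ infected vertices in $W(t)$. Iterating \eqref{eq:step}, their number reaches $N(t)$ or more, except with probability
\[
\psi(e^{-C_0t}N),\qquad\text{where}\quad\psi(x):=2\sum_{i\ge0}e^{-2^ix/10}.
\]
If $t>t_*$, at least $N(t)/2$ vertices of $W(t-1)$ are then infected. So we can repeat the argument at scale $t-1$, with failure probability $o(1)$ as $n\to\infty$. After finitely many repetitions, at least $N(t_*)$ vertices of $W(t_*)$ are infected.

From then on, the number of infected vertices in $W(t_*)$ moves in steps of one. When it equals $N(t_*)$, begin a trial of \eqref{eq:step}, unless one is in progress. Extinction requires a failed trial. Each trial fails with conditional probability at most $2e^{-2cn}$, where $c>0$ depends on $t_*$ but not on $t$. Every trial after the first begins at a recovery mark, so the expected number of trials begun within time $e^{cn}$ is at most $1+ne^{cn}$.

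We conclude that, uniformly over initial states with at least $N$ infected vertices in $W(t)$,
\begin{equation}\label{eq:long}
\P(T<e^{cn})\le\psi(e^{-C_0t}N)+o(1).
\end{equation}
If at least $\varepsilon n$ vertices are infected, choose $t\ge t_*$ with $\varepsilon_t\le\varepsilon/2$. Then \eqref{eq:long} with $N=\lceil\varepsilon n/2\rceil$ proves conclusion (ii).

\medskip\noindent\textbf{Step 3: from one infected vertex to the core.}
Let $o$ be the initial vertex. Fix a large $k$ and put $t=t_k$. Let $\mathcal H_k$ be the event that $|I_s|$ reaches $2^k$ by time $k^3$, before any vertex at distance $k^4$ from $o$ is infected. By Proposition~\ref{prop:tree} and \eqref{eq:speed}, $\liminf_k\P_{\TT}(\mathcal H_k)\ge\theta$. By local convergence, $\P_{G_n}(\mathcal H_k)\to\P_{\TT}(\mathcal H_k)$.

Next we check that the ball of radius $k^4$ around $o$ is likely to lie in $W(t)$. Let $K'=(2m)^{2k^4}$. Suppose that the ball of radius $2k^4$ around $o$ has at most $K'$ vertices. If $o$ is within distance $k^4$ of a vertex $v\in B(t)$, then the ball of radius $k^4$ around $v$ also has at most $K'$ vertices. There are thus at most $K'|B(t)|$ such vertices $o$. Applying Markov's inequality to the size of the ball in $\TT$, we get
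\[
\limsup_{n\to\infty}\P\big(\operatorname{dist}(o,B(t))\le k^4\big)\le K'\varepsilon_{t_k}+O(4^{-k^4}).
\]
This tends to $0$ as $k\to\infty$, since $\varepsilon_{t_k}$ is doubly exponentially small in $k$.

On $\mathcal H_k$ and outside this last event, $2^k$ vertices of $W(t)$ are infected at a stopping time. By \eqref{eq:long},
\[
\liminf_{n\to\infty}\P(T\ge e^{cn})\ge\P_{\TT}(\mathcal H_k)-K'\varepsilon_{t_k}-O(4^{-k^4})-\psi(2^ke^{-k/4}).
\]
The constant $c$ does not depend on $k$. Letting $k\to\infty$ proves conclusion (i).
\end{proof}

It remains to see that, under (A) or (B), the hypotheses of Theorem~\ref{thm:general} cover every surviving process. We use a weight function of Pemantle \cite{Pem}.

\begin{lemma}\label{lem:weak}
Assume {\rm(A)} or {\rm(B)}. If $R_0<1$, then $\theta_w=\theta$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the maximal value of $D$. Put $\nu=\sqrt{\Delta-1}$ and $\lambda_0=1/(m-1)$, so that $\lambda<\lambda_0$. The SIRS infected set is contained in that of the contact process built from the same arrows and recovery marks. The contact process is monotone in the rate and in the graph. It therefore suffices to show that the contact process $A_s$ with rate $\lambda_0$ on the $\Delta$-regular tree spends finite expected time at its starting vertex.

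Orient this tree so that every vertex has one parent and $\nu^2$ children. Let $h(v)$ be the generation of $v$, with the starting vertex in generation $0$. Put
\[
X=\sum_{v\in A}\nu^{-h(v)},\qquad Y=\sum_{v\in A,\ \mathrm{parent}(v)\in A}\nu^{-h(v)}.
\]
The generator $\Omega$ of the contact process satisfies
\[
\Omega X=-X+\lambda_0(\nu X-Y)+\lambda_0\nu(X-Y),\qquad
\Omega Y\ge-2Y+\lambda_0(\nu X-Y)+\lambda_0(X-Y).
\]
With $\chi=(1+\nu)/(2m)$, the terms in $Y$ cancel and we get
\[
\Omega(X-\chi Y)\le-\gamma X,\qquad\gamma:=\lambda_0\Big(m-1-2\nu+\frac{(1+\nu)^2}{2m}\Big).
\]
Under (B) we have $2\nu\le m-1$, so $\gamma>0$ and $\chi<1$. This includes (A) with $d\ge7$. For $d=5,6$ we have $m=\nu^2$ and $\chi<1$, and the bracket equals $\frac18$ and exceeds $\frac12$, respectively.

Since $X-\chi Y\ge0$, it follows that $\E\int_0^\infty X_s\,ds\le1/\gamma$. So the root of $\TT$ is infected for a finite total time in the SIRS process. Each infection lasts an independent exponential time, so there are only finitely many of them.
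\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sharp} and~\ref{thm:critical}]
If $\theta=0$, Theorem~\ref{thm:sharp} follows from \eqref{eq:local}. Suppose that $\theta>0$. Under (C), hypothesis (c) of Theorem~\ref{thm:general} holds. Under (A) or (B), either $R_0\ge1$, or Lemma~\ref{lem:weak} gives $\theta_w>0$. So Theorem~\ref{thm:general} applies in every case. This proves Theorem~\ref{thm:sharp} and shows that $\{\theta>0\}$ is open. By the same theorem, this set contains $\{R_0\ge1\}$, and under (C) it is the whole quadrant.

An open set contains none of its boundary points, so $\theta=0$ at each of them. Finally, $\theta=\inf_u\P_{\TT}(T>u)$, and each of these probabilities is continuous in $(\lambda,\rho)$ by \eqref{eq:speed}. Thus $\theta$ is upper semicontinuous, and hence continuous wherever it vanishes.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} E. Andjel and R. Schinazi. A complete convergence theorem for an epidemic model. \emph{J. Appl. Probab.} 33 (1996).
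\bibitem{BNNS} S. Bhamidi, D. Nam, O. Nguyen and A. Sly. Survival and extinction of epidemics on random graphs with general degree. \emph{Ann. Probab.} 49 (2021).
\bibitem{CD} S. Chatterjee and R. Durrett. Contact processes on random graphs with power law degree distributions have critical value 0. \emph{Ann. Probab.} 37 (2009).
\bibitem{CSW} S. Chatterjee, D. Sivakoff and M. Wascher. The effects of individual versus community-influenced isolation on SIS epidemic persistence on finite random graphs. Preprint (2025).
\bibitem{FSP} S. C. Ferreira, R. S. Sander and R. Pastor-Satorras. Collective versus hub activation of epidemic phases on networks. \emph{Phys. Rev. E} 93 (2016).
\bibitem{FGKKP} T. Friedrich, A. G\"obel, N. Klodt, M. S. Krejca and M. Pappik. Analysis of the survival time of the SIRS process via expansion. \emph{Electron. J. Probab.} 29 (2024).
\bibitem{GKK} A. G\"obel, N. Klodt and M. S. Krejca. Reemergence of the epidemic threshold in SIRS infections on connected stars. arXiv:2605.19835.
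\bibitem{Gol} O. Goldreich. \emph{Modern Cryptography, Probabilistic Proofs and Pseudorandomness}. Springer, 1999.
\bibitem{HDM} Z. He, S. Dhara and D. Mukherjee. Waning immunity fails to restore a positive epidemic threshold on power-law networks. arXiv:2604.24684.
\bibitem{vdH} R. van der Hofstad. \emph{Random Graphs and Complex Networks, Volume 2}. Cambridge University Press, 2024.
\bibitem{JLM} B. Jahnel, L. L\"uchtrath and C. M\"onch. Phase transitions for contact processes on sparse random graphs via metastability and local limits. arXiv:2505.22471.
\bibitem{Jan} S. Janson. The probability that a random multigraph is simple. \emph{Combin. Probab. Comput.} 18 (2009).
\bibitem{LS} S. Lalley and W. Su. Contact processes on random regular graphs. \emph{Ann. Appl. Probab.} 27 (2017).
\bibitem{LN} P. Lam and O. Nguyen. Supercriticality of the SIRS on random networks. arXiv:2604.28150.
\bibitem{LNY} P. Lam, O. Nguyen and I. Yang. Optimal bound for survival time of the SIRS process on star graphs. arXiv:2412.21138.
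\bibitem{MSZ} G. Morrow, R. Schinazi and Y. Zhang. The critical contact process on a homogeneous tree. \emph{J. Appl. Probab.} 31 (1994).
\bibitem{MSTV} T. Mountford, R. Santos, C. Terra and M. E. Vares. The contact process with temporary immunity on $\mathbb Z$. arXiv:2611.19114.
\bibitem{MV} J.-C. Mourrat and D. Valesin. Phase transition of the contact process on random regular graphs. \emph{Electron. J. Probab.} 21 (2016).
\bibitem{Pem} R. Pemantle. The contact process on trees. \emph{Ann. Probab.} 20 (1992).
\bibitem{Silva} J. C. M. Silva, D. H. Silva, F. A. Rodrigues and S. C. Ferreira. Comparison of theoretical approaches for epidemic processes with waning immunity in complex networks. \emph{Phys. Rev. E} 106 (2022).
\end{thebibliography}

\end{document}
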